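# Clusters of analytic curves and positive closed currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the support of a positive closed current of bidimension (1,1) in a domain in $\mathbb C^n$ is, on every compact set, a Hausdorff limit of analytic curves whose boundaries lie outside this set. This extends to curves in all dimensions the approximation of supports that Duval and Sibony proved for hypersurfaces.

As a consequence we describe all clusters of analytic curves in a pseudoconvex domain: they are exactly the closed sets that satisfy an inequality coming from Stokes' formula. We also determine which points lie on compact Riemann surfaces with the whole boundary in a given open set, and we find curves on which a continuous maximal function is almost harmonic.

## §0. Introduction

Take a sequence of irreducible closed analytic curves in a domain $D\subset\mathbb C^n$, $n\ge2$, with no bound on their areas. Its *cluster* is the set of points of $D$ each neighbourhood of which meets infinitely many different curves of the sequence. Poletsky [12] asked how much of the analytic nature of the curves survives in the cluster.

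It may contain no analytic disk, by examples of Stolzenberg [14] and Wermer [18]. It does satisfy the local maximum principle, and [12] finds a two constants theorem and some uniqueness properties in it. These are necessary conditions. Our aim is a condition that is also sufficient.

The integral of an exact compactly supported form over a closed curve is zero. We shall show that this fact accounts for everything a cluster inherits. The difficulty is to produce curves, and it is resolved by the following theorem.

By a *compact curve* we mean a holomorphic map $F:R\to\mathbb C^n$ of a compact bordered Riemann surface, possibly disconnected, that is nonconstant on each component.

**Theorem 0.1.** *Let $D\subset\mathbb C^n$ be any open set, and let $A$ be the support of a positive closed current $T$ of bidimension $(1,1)$ on $D$. For every compact $L\subset D$ and every $\tau>0$ there is a compact curve $F:R\to D$ such that*

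1. *$F(\partial R)\cap L=\emptyset$;*
2. *every point of $F(R)$ is within $\tau$ of $A$;*
3. *every point of $A\cap L$ is within $\tau$ of $F(R)$.*

The description of clusters is Theorem 5.2. Another consequence concerns hulls. Poletsky [12], [13] described polynomial hulls by disks with *most* of the boundary near a compact set. Duval and Sibony [7] described them by positive currents with a condition on $dd^cT$. One cannot in general bring the *whole* boundary near the set, whatever the genus, because of the argument principle (Stolzenberg [15]). Theorem 5.1 shows that this can be done exactly when the current can be taken closed away from the set. In §6 we apply Theorem 0.1 to maximal functions.

The closest earlier results are in codimension one. Lelong and Demailly approximated positive closed currents of bidegree (1,1) weakly by divisors; see [4]. Duval and Sibony [7] obtained convergence of supports as well, and Guedj [10] extended their work to other manifolds. These proofs rest on a plurisubharmonic potential, so they give curves only when $n=2$. Weak approximation can fail for currents of bidimension (2,2) on projective manifolds (Babaee and Huh [1]). For $n\ge3$ we know of no earlier theorem giving even one curve with properties 1 and 2. Our statement is about sets: we make no claim about areas, genera, or weak convergence to $T$.

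Here is the plan of the proof. It is easy to find a map $F$ of a Riemann surface into a neighbourhood of $A$ with $\bar\partial F$ small. But the genus grows as the error decreases, and the constant in the $\bar\partial$-problem is then out of control. So we keep changing the surface.

- The error is traded for simple poles. Each pole is replaced by a neck leading to an analytic disk prepared in advance. The disk reaches far from $L$, and most of the disturbance is sent there.
- At first there are many more poles than disks. We take many translates of the surface and merge large groups of poles into single ones.
- When the error has become small compared with the size of the surface, we pass to unbranched coverings on which it can be concentrated on a small set. From then on the constant in the $\bar\partial$-problem hardly grows, the error keeps decreasing, and finally it can be removed.

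Trading a $\bar\partial$-error for attached curves goes back to Runge's theorem and its nonlinear versions (Donaldson [5]). It is also akin to the attaching of teeth in Graber, Harris and Starr [9]. The duality between currents and 1-forms in §5 is Sullivan's [16].

## §1. Disks and closed currents

We write $U$ for the unit disk, $\omega=dd^c|z|^2$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. We normalize $dd^c\log|t|=\delta_0$ on $\mathbb C$. Currents have bidimension (1,1) unless stated otherwise. The letter $e$ denotes one of the coordinate vectors of $\mathbb C^n$.

In §§1–4 we fix $T,A,L,\tau$ as in Theorem 0.1, with $A\cap L\neq\emptyset$. We also fix open sets $L\subset D_1\Subset D_0\Subset D$, and put
$$W=\{z\in D_0:\operatorname{dist}(z,A)<\tau/2\}.$$

**Lemma 1.1.** *If $\psi$ is continuous and plurisubharmonic near $a\in A$, then $\psi+\log\langle z\rangle$ has no local maximum on $A$ at $a$.*

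*Proof.* Otherwise subtract a small multiple of $|z-a|^2$, smooth, and add a constant. We get a smooth strictly plurisubharmonic $\psi_1$ near a closed ball about $a$, positive at $a$ and negative where $A$ meets the sphere. Let $\chi$ be smooth, convex, and zero exactly on $(-\infty,0]$. The integral of $T\wedge dd^c\chi(\psi_1)$ over the ball is positive. It also vanishes, since $T$ is closed. ∎

We smooth currents by averaging their images under the maps $z\mapsto z+Mz+v$. We use a smooth density that is positive exactly where $\|M\|^2+|v|^2<r^2$, with the Hilbert–Schmidt norm and $r$ small. Call the result the *$r$-average*.

The vectors $Ma+v$ fill the ball of radius $r\langle a\rangle$. The maps sending $a$ to a given point have an open set of linear parts. Hence the $r$-average of a positive current is strictly positive on the union of the balls $B(a,r\langle a\rangle)$, with $a$ in the support, and vanishes at all other points.

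Let $V\subset W$ be open. A *$V$-family* is a holomorphic map $\Phi(\zeta,t)$ of a neighbourhood of $\overline U^2$ into $W$ that sends $(\partial U\times\overline U)\cup(\overline U\times\{0\})$ into $V$. Let $V^h$ be the union of the sets $\Phi(\overline U^2)$ over all $V$-families. It is open and contains $V$. After reparametrization, each of its points has the form $\Phi(0,t_0)$ with $t_0\in U$.

**Lemma 1.2.** *Let $\Phi$ be a $V$-family, $t_0\in U$, and let $\kappa<1$ be close to $1$. There are a measure $\nu\ge\delta_{t_0}$ on $\overline U$ and a real current $\Theta'$ with compact support in $V$ such that*
$$\Theta=\int[\Phi(\kappa U,t)]\,d\nu(t)+\Theta'$$
*is closed.*

*Proof.* Let $P$ be the Poisson kernel of $t_0$ and $N=\max P$. Put $\nu=\delta_{t_0}+(N-P)\,d\vartheta/2\pi$. The measure $\nu-N\delta_0$ annihilates harmonic functions, so its logarithmic potential $\varphi(t)$ vanishes outside $\overline U$.

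Take $\chi(\zeta)$ with compact support in $U$ and equal to 1 near $\kappa\overline U$, and set $\Theta=\Phi_*dd^c(\chi\varphi)$. The current $dd^c(\chi\varphi)-\int[\kappa U\times\{t\}]\,d\nu$ is supported in the part of $\overline U^2$ where $|\zeta|\ge\kappa$ or $t=0$. The map $\Phi$ sends this part into $V$. ∎

**Lemma 1.3.** *There are a smooth positive closed current $T_1$ on $D_0$, supported in $W$, and an open set $V\supset A\cap D_0$ on which $T_1$ is strictly positive, such that no component of $V$ lies in $\overline D_1$ and*
$$Q:=\operatorname{supp}T_1\cap\overline D_1\subset V^h .$$

*Proof.* Let $T_0$ be the $r$-average of $T$ for a small $r$, and let $V_0\subset D_0$ be the set where it is strictly positive. No component of $V_0$ lies in $\overline D_1$. Otherwise the restriction of $T_0$ to it would be a nonzero positive closed current with compact support.

Consider pairs $(T',V)$ of the following kind. The current $T'$ is smooth, positive and closed on $D_0$. It is strictly positive on the open set $V$, where $V_0\subset V\subset W$. Every component of $V$ meets $V_0$, and $\operatorname{supp}T'\subset\operatorname{supp}T_0\cup V^h$. Adding the currents and uniting the sets of two pairs gives a pair. Let $V_\infty$ be the union of all the sets $V$.

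Let $x=\Phi(0,t_0)\in V^h\setminus V$. Add to $T'$ a small multiple of a very fine average of the current $\Theta$ of Lemma 1.2. The contribution of $\Theta'$ is dominated by $T'$. We obtain a pair whose set is the union of $V$ and a neighbourhood of $\Phi(\kappa\overline U,t_0)$. By compactness every $V_\infty$-family is a $V$-family for some pair, so $V_\infty^h=V_\infty$. By the Hartogs criterion, $V_\infty\cap B$ is pseudoconvex for every ball $B\subset W$.

Suppose that a point $x\in\overline V_0\cap\overline D_1$ is not in $V_\infty$. Take $a\in A$ with $|x-a|\le r\langle a\rangle$, and put $B=B(a,3r\langle a\rangle)$. Let $\Delta(y)$ be the distance from $y$ to the complement of $V_\infty\cap B$. For $y\in A$ near $a$ we have $\Delta(y)\ge r\langle y\rangle$, with equality at $a$. Since $-\log\Delta$ is plurisubharmonic, this contradicts Lemma 1.1.

So some pair has $V\supset\overline V_0\cap\overline D_1$, and this pair is the required one. ∎

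**Lemma 1.4.** *There are equally spaced radii $0<\rho_0<\rho_1<\rho_2<\rho<1$, numbers $\beta,b,s\in(0,1)$, and a finite measure $\nu$ on a compact family of analytic disks $P:\{|\zeta|\le\rho\}\to W$ with these properties.*

1. *$P(\zeta)=y+\zeta e+O(\zeta^4)$. We call $y$ the centre and $e$ the direction.*
2. *$P$ maps the annulus $\rho_0\le|\zeta|\le\rho$ into $V$. It maps the part of this annulus in some sector of opening $\beta$ outside $\overline D_1$.*
3. *For each $e$, the distribution of the centres of the disks with direction $e$ is at least $2b$ times Lebesgue measure on the $s$-neighbourhood of $Q$.*
4. *$\int[P]\,d\nu+T_2$ is closed on $D_0$ for some smooth positive $T_2$ supported in $\operatorname{supp}T_1$.*

*Proof.* Write $x\in Q$ as $\Phi(0,t_0)$. Extend $\Phi$ to $(\overline U\cup[1,3])\times\overline U$ as follows. For $1\le\zeta\le2$ use $\Phi(1,(2-\zeta)t)$. For $2\le\zeta\le3$ follow a path in $V$ from $\Phi(1,0)$ to a point outside $\overline D_1$.

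By Taylor expansion in $t$ and Mergelyan's theorem, this map is a uniform limit of polynomial maps sending $(0,t_0)$ to $x$. Restrict a good approximation to a thin Jordan domain with analytic boundary around $\overline U\cup[1,3]$, and compose with a Riemann map fixing 0. We get a $V$-family $\Phi_1$ with $\Phi_1(0,t_0)=x$ and $\Phi_1(\zeta_1,\overline U)\cap\overline D_1=\emptyset$ for some $\zeta_1\in\partial U$.

For small $\gamma>0$ the maps $\Phi_1(\zeta^4,t)+\gamma\zeta e$ and their small translates are $V$-families. Apply Lemma 1.2 and average over these translations with a smooth density. The atom at $t_0$ gives centres with positive density near $x$.

Finitely many such neighbourhoods cover $Q$. Use a common $\gamma$ and a common $\kappa$, take $\gamma\zeta$ as the new coordinate, and add a small multiple of the sum of these closed currents to $T_1$. The averaged terms $\Theta'$ are dominated by $T_1$. ∎

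From now on $C$ denotes constants that depend only on the data fixed so far.

## §2. Models

The following polynomials push a disturbance at the centre of a disk out through its sector.

**Lemma 2.1.** *There is $B\ge1$ such that for every $\theta\in(0,1/2)$ and every sector of opening $\beta$ there is a polynomial $g$ with*

- *$|g-1|\le\theta|\zeta|^4$ for $|\zeta|\le\rho_0/2$;*
- *$|g|\le\theta$ for $\rho_0\le|\zeta|\le\rho$ outside the sector;*
- *$|g|\le\theta^{-B}$ for $|\zeta|\le\rho$.*

*Proof.* The union of the small disk and the slit annulus has connected complement. Consider the function equal to 0 near the disk and to $-\zeta^{-4}$ near the slit annulus. By the Bernstein–Walsh theorem [17], polynomials $p$ of degree $N$ approximate it with error $Cq^N$, $q<1$. They are bounded by $C^N$ for $|\zeta|\le\rho$. Take $g=1+\zeta^4p$ with $N$ proportional to $\log(1/\theta)$. ∎

With a small number $\varepsilon>0$ we associate
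$$\theta=\varepsilon^{1/(20B+20)},\qquad \eta=\theta^{1/(8n+20)},\qquad K=\lceil\log^2\varepsilon\rceil,\qquad \varepsilon'=\theta^{1/2}\varepsilon .$$
Thus $\theta^{1/4}=\eta^{2n+5}$. We write $\eta'$ for the value of $\eta$ associated with $\varepsilon'$.

The notation $X\lesssim Y$ means $X\le K^CY$. Such factors are smaller than any fixed negative power of $\varepsilon$. We always assume that $\varepsilon$ is below a threshold depending only on the fixed data.

A conformal metric $\sigma$ is *regular* if each point is the centre of a coordinate disk $\{|z|<10\}$ in which $\log(\sigma/|dz|)$ vanishes at 0 and has Lipschitz constant at most $1/100$. Multiplication by a constant $\ge1$ preserves regularity. If the condition holds with radius $1/C$ and Lipschitz constant $C$, then a multiple of $\sigma$, with a factor depending only on $C$, is regular.

Distances, areas and norms of forms will refer to $\sigma$. The unit balls centred at a maximal $\frac12$-separated set have bounded overlap and carry a partition of unity with bounded gradients. Their number is at most $C$ times the area. Besides $\|f\|_\infty$ we use
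$$\|f\|_*^2=\sum\ \sup\nolimits_{\text{ball}}|f|^2,$$
where the sum is over these balls. Up to a factor $C$ it does not depend on their choice.

**Definition.** A *model* consists of the following data.

First, a compact Riemann surface $S$ without boundary, possibly disconnected, with a regular metric $\sigma$, a *weight* $m>0$ and a closed subset $Z$. The set $Z$ will be thrown away at the end.

Second, finitely many disjoint coordinate disks in $S$, of three kinds: *free ports* $\{|\zeta|\le\rho_2\}$, *used ports* $\{|\zeta|\le\rho_0\}$, and *caps* $\{|\xi|\le1/8\}$. Used ports are paired bijectively with caps, and each pair carries a number $\delta$ with $0<16|\delta|<\rho_0$. For each pair delete $\{|\xi|<1/8\}$ and $\{|\zeta|<8|\delta|\}$ and glue by $\xi\zeta=\delta$. Call the resulting surface $\Sigma$.

Third, a continuous map $F:\Sigma\to\mathbb C^n$ of class $W^{1,2}$. Its *error* $f$ is $\bar\partial F$ off $Z$ and $0$ on $Z$. We require $f$ to be bounded.

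The model has *drift* $d$ and *mesh* $\eta$ if the following conditions hold.

**(A)** The 200-neighbourhood in $S$ of each port or cap, called its *guard*, is a concentric disk inside $\{|\zeta|<\rho\}$ or $\{|\xi|<1/4\}$. On it $\sigma$ is a constant multiple of $|d\zeta|$ or $|d\xi|$. The guards are disjoint and $f=0$ on them. On a free port $F=y+\zeta e+O(\zeta^4)$.

**(B)** $Z$ misses the guards of caps and the disks $\{|\zeta|<\rho_0\}$. In the guard of each port it contains all points with $|\zeta|\ge\rho_0$ in some sector of opening $\beta$. Each component of $S$ contains an open disk that lies in $Z$ and misses the guards.

**(C)** $F$ maps

- $\Sigma\setminus Z$ into the $d$-neighbourhood of $W$;
- the points of $S\setminus Z$ outside the caps and the disks $\{|\zeta|<\rho_0\}$ into the $d$-neighbourhood of $Q$;
- the points of $S\setminus Z$ within distance 1 of $Z$ into the $d$-neighbourhood of $\mathbb C^n\setminus D_1$.

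**(D)** Let $I$ be a half-open coordinate cube of side $\eta$ in the $(s-d)$-neighbourhood of $Q$. For each $e$, at least $(b-d)\,m\operatorname{vol}I$ free ports with direction $e$ have centres in $I$.

By (A), the error is also a form on $S$. By (B) and (C), the term $O(\zeta^4)$ in (A) is uniform.

The *size* $\Lambda\ge3$ of a model is a number such that $\operatorname{area}S\le\Lambda m$ and each guard has area at most $\Lambda$. The *energy* $\mathcal E$ is the Dirichlet integral of $F$ over the part of $S\setminus Z$ outside ports and caps.

Fix a positive $d_0<\min(s/4,\,b/2,\,\tau/2)$ such that $3d_0$ is less than both $\operatorname{dist}(L,\partial D_1)$ and $\operatorname{dist}(D_0,\partial D)$. All our drifts will be less than $d_0$.

**Lemma 2.2.** *For every small $\varepsilon$ there is a model of drift $d_0/2$ and mesh $\eta$ with*
$$\|f\|_\infty\le\varepsilon,\qquad\|f\|_*^2\le\varepsilon^2m,\qquad\mathcal E\le m/\eta,\tag{1}$$
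*in which $F$ agrees near each free port with a disk from Lemma 1.4.*

*Proof.* Multiply $T_2$ by a fixed cut-off function equal to 1 near $\overline D_1$. Approximate the product in mass by a current with constant positive coefficients on small cubes. On each cube this current is a finite sum of integrals of parallel polygons lying in complex lines. Replace these integrals, and also $\int[P]\,d\nu$, by Riemann sums with positive rational coefficients.

We obtain a chain $X$ of complex polygons and disks $P$, of bounded mass. By part 4 of Lemma 1.4, $\partial X=\partial Y$ near $\overline D_1$, where $Y$ is a real normal 2-current of arbitrarily small mass. The polygons and $Y$ lie as close to $\operatorname{supp}T_1$ as we please.

Apply the deformation theorem [8, 4.2.9] to $Y$ with a very fine grid. Near $\overline D_1$ it replaces $Y$ by a real polyhedral chain plus a Lipschitz cylinder joining $\partial X$ to the grid, both of small mass. The boundary condition on the polyhedral chain is a linear system with rational coefficients. So the chain can be taken rational. Let $Y_1$ be the resulting Lipschitz chain, and let $m$ be a common denominator of $X$ and $Y_1$.

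After subdivision and insertion of triangles of zero area, the edges of the cells of $m(X-Y_1)$ cancel in pairs near $\overline D_1$. Glue along these pairs. We get a compact oriented surface and a Lipschitz map $F$ of it into $W$ that sends the boundary outside $\overline D_1$.

Give the cells of $X$ their complex structures. Give the cells of $Y_1$ the conformal structures of the pulled-back metric plus a very small flat metric. The measurable Riemann mapping theorem makes the surface a Riemann surface. The Dirichlet integral of $F$ is at most $Cm$. The integral $m^{-1}\int|\bar\partial F|^2$ is as small as we please, since only $Y_1$ contributes to it.

Smooth $F$, leaving it unchanged near the disks $\{|\zeta|\le\rho_2\}$. These are the free ports, and there are no caps. Let $S$ be the double of the surface, with $F$ extended smoothly. Let $Z$ consist of the second half together with $F^{-1}(\mathbb C^n\setminus D_1)$, less the disks $\{|\zeta|<\rho_0\}$. Discard the components containing no port.

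Take a smooth conformal metric equal to $|d\zeta|$ near the ports and multiply it by a large constant. As the constant grows, $\|f\|_\infty\to0$ and $\limsup\|f\|_*^2\le C\int|\bar\partial F|^2$, the integral being over the first half. Conditions (A)–(C) hold. Condition (D) follows from part 3 of Lemma 1.4 if the Riemann sum is fine enough. ∎

We have no control over the size of this first model.

## §3. Operations on models

A *model with poles* is defined in the same way, except that $F$ may have finitely many simple poles. Each has a coordinate disk $\{|\xi|<1\}$ on which $\sigma=C|d\xi|$ and
$$F=\frac{\delta e}{\xi}+x+\varphi(\xi),\qquad\varphi\text{ holomorphic},\quad\varphi(0)=0.\tag{2}$$
These disks are disjoint from each other, from $Z$ and from the guards. On them (C) refers to the *regular part* $x+\varphi$. We put
$$\lambda=|\delta|+\sup|\varphi|,\qquad t=|\delta|\sup|\varphi| .$$
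In the energy, the integral over the disk is replaced by $\lambda^2$.

To *replicate* a model by a finite list of vectors $v$ is to take disjoint copies with the maps $F+v$, adding their weights. This increases the drift by at most $\max|v|$. It does not change $\Lambda$, $\mathcal E/m$ or $\|f\|_*^2/m$.

Each operation below increases the drift by at most $C\eta$. Each ends by multiplying the metric by a constant, which restores regularity and the width of the guards. We shall not repeat this every time.

### Trading the error for poles

**Lemma 3.1.** *Let $f=f'+f''$, where both terms vanish on $Z$ and on the guards and are bounded by $\varepsilon^{1/2}$. Let $N$ unit balls cover $\operatorname{supp}f'$. Then there is a model with poles on the same $S$, with the metric increased by a factor $\lesssim1$, such that*

1. *there are $\lesssim N$ poles, and each has $|\delta|\lesssim\|f'\|_\infty$;*
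2. *the new error is $\lesssim\varepsilon\|f'\|_\infty+\|f''\|_\infty$.*

*If $f''=0$, then the new error has $*$-norm $\lesssim\varepsilon\|f\|_*$, the new energy is $\lesssim\mathcal E+\|f\|_*^2$, and $\sum|\delta|^2\lesssim\|f\|_*^2$.*

*Proof.* Split $f'$ into at most $CN$ pieces $f_j$ with bounded overlap. Each is parallel to a coordinate vector and is supported in $\{|z|<3/2\}$ in a chart of the regular metric.

Let $v$ be the Cauchy transform of $f_j$. Then $\bar\partial v=f_j$, both $\sup|v|$ and $\|dv\|_{L^2}$ are at most $C\|f_j\|_\infty$, and $v=\sum_{k\ge1}c_kz^{-k}$ for $|z|>3/2$. For $2\le|a|\le3$ take the nodes $z_l=a\exp(2\pi il/K)$ and put
$$q(z)=\frac1K\sum_{l=1}^K\frac{z_lv(z_l)}{z-z_l}.$$
For $|z|>3$,
$$q(z)=\sum_{p\ge1}z^{-p}\sum_{k\equiv p\ (\mathrm{mod}\ K)}c_ka^{p-k}.$$
Hence $|q-v|\le C(3/4)^K\|f_j\|_\infty\le\varepsilon\|f_j\|_\infty$ for $|z|\ge6$.

Add $\chi\cdot(q-v)$ to $F$, where $\chi=1$ for $|z|\le6$ and $\chi=0$ for $|z|\ge7$. Off the nodes this replaces $f_j$ by $(q-v)\bar\partial\chi$.

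Choose the numbers $a$ one after another so that all nodes are $10K^{-2}$ apart. This is possible: each of the $K$ new nodes must avoid at most $CK$ old ones, which excludes a set of values of $a$ of area $O(K^{-2})$. Near a node put $\xi=K^2(z-z_l)$. The disks $\{|\xi|\le3\}$ are disjoint.

If such a disk meets $Z$, remove its pole with a cut-off function and add the disk to $Z$. Otherwise take the Cauchy transform of the part of the current error in $\{|\xi|\le2\}$, cut it off in $2\le|\xi|\le3$, and subtract it from $F$. This increases the local bound for the error by a factor $C$, and gives (2) for $|\xi|<2$.

Apart from the singular terms in (2), everything added to $F$ is locally $\lesssim$ the nearby supremum of $|f'|+|f''|$, both uniformly and in $W^{1,2}$. Also $\sup_{|\xi|<1}|\varphi|^2\le C\int_{|\xi|<2}|\varphi'|^2$. These bounds give all the estimates.

Finally, replace $\sigma$ by $K^2\sigma$, patched in $1\le|\xi|\le2$ so that it equals $|d\xi|$ for $|\xi|\le1$. All changes of $F$ and $Z$ occurred within distance 20 of $\operatorname{supp}f'$, and $Z$ grew by at most $CK^{-2}$ in the old metric. So (A)–(D) are preserved. ∎

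### Merging poles

**Lemma 3.2.** *Let $0<\ell\le r$ and $\Omega=\ell\mathbb Z[i]\cap\{|w|\le r\}$. For any $\zeta$, the sums over $w\in\Omega$ with $|\zeta-w|\ge\ell/2$ satisfy*
$$\sum\frac1{|\zeta-w|}\le\frac{Cr}{\ell^2},\qquad\Big|\sum\frac1{(\zeta-w)^2}\Big|\le\frac C{\ell^2},\qquad\sum\frac1{|\zeta-w|^3}\le\frac C{\ell^3}.$$

*Proof.* Only the second bound needs comment. Compare the sum with $\ell^{-2}$ times the integral of $(\zeta-w)^{-2}$ over $\{|w|\le r,\ |w-\zeta|\ge\ell\}$. Interior cells give a discrepancy $O(\ell^{-2})$, by the third bound. So do the cells meeting $|w|=r$, since $O(j)$ of them lie within $j\ell$ of $\zeta$.

In the integral, a circle $|w-\zeta|=y$ contributes only if it crosses $|w|=r$. Thus the integral is bounded unless $r/2\le|\zeta|\le2r$. In that case the relevant circles have $y_0\le y\le3r$, where $y_0=\big||\zeta|-r\big|$. Such a circle meets the disk in an arc of half-angle $\alpha$ with $|\cos\alpha|\le C(y_0/y+y/r)$. So the integral is at most $\int|\sin2\alpha|\,dy/y\le C$. ∎

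**Lemma 3.3.** *Suppose a model with poles has $\lesssim\Lambda m$ poles, and*
$$|\delta|\lesssim\varepsilon,\qquad\sum|\delta|^2\lesssim\varepsilon^2m,\qquad\mathcal E\lesssim m/\eta .$$
*Then there is a model with poles, whose weight we again call $m$, in which*
$$\text{there are at most }\eta^{2n+1}m\text{ poles, each with }|\delta|\le\varepsilon^{2/5}\text{ and }t\lesssim\varepsilon\theta^{-1/4}.\tag{3}$$
*The added error has sup-norm $\lesssim\theta^2\varepsilon$ and $*$-norm $\lesssim\theta^2\varepsilon\sqrt m$. The new energy is $\lesssim m/\eta$ and the new size is $\lesssim\Lambda\log\Lambda$. Near free ports $F$ is only translated.*

*Proof.* Remove the poles with $|\delta|<\varepsilon^2/\Lambda$ by cut-off functions. The error this creates is within the stated bounds. For the other poles put
$$\ell=\theta^{-1}\sqrt{\lambda|\delta|}\ \ge|\delta|/\theta,\qquad\text{and let}\qquad r=\varepsilon^{1/2}\theta^{-9/8}.$$
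By the Cauchy–Schwarz inequality,
$$\sum\ell^2/r^2\lesssim\theta^{1/4}\eta^{-1/2}m\le\eta^{2n+4}m.\tag{4}$$

*One sphere.* Consider a pole (2) with $\ell<r$, and let $\Omega$ be as in Lemma 3.2. On the Riemann sphere with the disks $|\zeta-w|\le|\delta|$, $w\in\Omega$, removed, consider the map
$$x+\zeta e+G(\zeta),\qquad G(\zeta)=\sum_{w\in\Omega}\varphi\Big(\frac\delta{\zeta-w}\Big).\tag{5}$$
Let $G_w$ be $G$ with the term of $w$ omitted. We have $|\varphi(\xi)|\le\lambda|\xi|$ and $\varphi'(\xi)=\varphi'(0)+O(\lambda|\xi|)$ for $|\xi|\le1/2$. Lemma 3.2 therefore gives
$$|G_w|\le C\theta^2r,\qquad|G_w'|\le C\lambda|\delta|/\ell^2=C\theta^2\tag{6}$$
wherever $w$ is the nearest point of $\Omega$.

Put $o_w=we+G_w(w)$, so $|o_w|\le Cr$. In the coordinate $\xi=\delta/(\zeta-w)$, on the annulus $1/4\le|\xi|\le1/2$, the map (5) equals
$$\frac{\delta e}\xi+x+\varphi(\xi)+o_w+O(\theta^2|\delta|).$$
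Up to a small error this is the given pole translated by $o_w$.

Suppose that for each $w$ we have a copy of the pole translated by $o_w+O(\theta^2|\delta|)$. Delete $\{|\xi|<1/4\}$ from that copy and $\{|\zeta-w|<4|\delta|\}$ from the sphere. Glue by $\xi(\zeta-w)=\delta$, and interpolate between the two maps on the annulus. This creates an error $O(\theta^2|\delta|)$ on each annulus.

The $|\Omega|\ge r^2/(C\ell^2)$ poles are now replaced by one pole, at $\zeta=\infty$. In the coordinate $3r/\zeta$ its number $\delta$ is $3r\le\varepsilon^{2/5}$. Since $|G|\le C\theta^2r$ for $|\zeta|\ge3r$, it has $t\le C\theta^2r^2=C\varepsilon\theta^{-1/4}$.

By (6), the values on the sphere (the regular part near $\infty$) are within $Cr$ of values of $x+\varphi$. Its energy is at most $C(r^2+|\Omega|\lambda^2)$.

Give the sphere the metric $|d\zeta|/\operatorname{dist}(\zeta,\Omega)$. Patch it with the old metric on the annuli, and with a multiple of $|d(3r/\zeta)|$ in $2r\le|\zeta|\le3r$. A constant multiple of the result is regular. The area of the sphere is at most $C|\Omega|\log(\ell/|\delta|)\lesssim|\Omega|\log\Lambda$.

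*Supplying the translates.* We work in stages $l=0,1,\dots$, using $r_l=2^{-l}r$ in place of $r$. At the start all poles are *pending*. At stage $l$, pending poles with $\ell\ge r_l$ are declared *final*.

For the others choose a very small $\mu>0$ and round every $o_w$ to a point $o'_w$ of $\mu\mathbb Z^{2n}$. Let $M$ be a common multiple of the numbers $|\Omega|$. Replicate the model by the points of
$$\Pi=\mu\mathbb Z^{2n}\cap[-2^{-l}\eta,\,2^{-l}\eta]^{2n},$$
each taken $M$ times.

Consider a pending pole and a point $v\in\Pi$ such that all $v+o'_w$ lie in $\Pi$. Take $M/|\Omega|$ spheres carrying the map (5) translated by $v$. Attach each of them to copies of the pole translated by the vectors $v+o'_w$. Do this for all such poles and points $v$. The poles of the spheres are final.

No translate of a pole is requested more than $M$ times. A translate at distance more than $Cr_l$ from the boundary of the cube is requested exactly $M$ times. So the fraction of the copies of each pole that remain pending is at most $Cr/\eta\le1/8$.

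Thus $m^{-1}\sum\ell^2$, summed over pending poles, decreases at least eightfold at each stage, while $r_l^2$ decreases fourfold. The number of poles made final at stage $l$, divided by the weight, is at most $C\,m^{-1}\sum\ell^2/r_l^2$. The process stops, because $\ell$ takes finitely many values. Summing over $l$ and using (4) gives (3).

Each copy of an original pole is attached to at most one sphere. This gives the bounds on the error, the energy and the size. ∎

### Attaching poles to ports

**Lemma 3.4.** *A model with poles that has mesh $\eta$ and satisfies (3) can be turned into a model without poles, of mesh $\eta'$. The new $S$ is a union of copies of the old one, and the metric is multiplied by a constant. The added error has sup-norm $\lesssim\theta^{3/4}\varepsilon$ and $*$-norm $\lesssim\theta^{3/4}\varepsilon\sqrt m$.*

*If $F$ is a translate of a disk from Lemma 1.4 near each free port, this remains true, and the new value of $\mathcal E/m$ is $\lesssim1+\mathcal E/m$.*

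*Proof.* Let $\mu=\eta/N$ with $N$ very large, and replicate by $\mu\mathbb Z^{2n}\cap[0,\eta)^{2n}$. Write $m_0$ and $m$ for the old and new weights, so that $m_0\eta^{2n}=m\mu^{2n}$.

Let $J$ be a half-open cell of the lattice within $s-d-C\eta$ of $Q$. Its translates by the negatives of our vectors tile a cube of side $\eta$. By (D), $J$ now contains the centres of at least $(b-d)m\mu^{2n}$ free ports of each direction. By (3), it contains the points $x$ of at most $\eta m\mu^{2n}$ poles. By (C), every point $x$ lies in such a cell.

So we can assign to each pole its own free port, with the same $e$ and with $|y-x|\le C\mu$. The unassigned ports satisfy (D) with mesh $\eta'$ and drift $d+C\eta$, provided $\mu$ is small enough.

For each pole declare $\{|\xi|\le1/8\}$ a cap and $\{|\zeta|\le\rho_0\}$ a used port, paired by the number $\delta$. Let $F_P$ be the old map on the port and let $g$ be given by Lemma 2.1. Let $\chi=1$ for $|\zeta|\le\rho_1$ and $\chi=0$ near $|\zeta|=\rho_2$. For $4|\delta|\le|\zeta|\le\rho_2$ define the new map to be
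$$F_P(\zeta)+\chi(\zeta)g(\zeta)\varphi(\delta/\zeta).\tag{7}$$

For $1/4\le|\xi|\le1/2$, with $\zeta=\delta/\xi$, this expression differs from (2) by $O(\mu+|\delta|^4)=O(\varepsilon^{8/5})$. We interpolate between them there.

The only other new error is $g\varphi\,\bar\partial\chi$. Off $Z$ it is at most $C\theta t\lesssim\theta^{3/4}\varepsilon$ in the coordinate $\zeta$. Since $\sigma$ is a constant multiple of $|d\zeta|$ there, its $*$-norm has the same bound. There are fewer than $m$ poles, so the estimates for the error follow.

For $|\zeta|\le|\delta|^{1/2}$ the value (7) is within $\eta$ of $x+\varphi(\xi)$. For larger $|\zeta|$ it is within $C(|\delta|^{1/2}+\theta^{-B}t)\le\eta$ of $F_P(\zeta)$. This gives (C).

For the energy, the annulus $1/8\le|\xi|\le1$ contributes $O(\lambda^2)$ when $\mu$ is small. Under the last hypothesis, the annulus $\rho_0\le|\zeta|\le\rho_2$ contributes $O(1)$. ∎

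### Concentrating the error

We first show that functions on $S$ can be moved to $\Sigma$ at little cost. In the next lemma $\theta\in(0,1/2)$ is arbitrary.

**Lemma 3.5.** *Let $u:S\to\mathbb C^n$ be continuous, with $\bar\partial u$ bounded, and holomorphic within distance 100 of the ports and caps. There is a map $\mathcal Tu$ on $\Sigma$ with $|\mathcal Tu|\le C\theta^{-B}\|u\|_\infty$ that is $O(\zeta^4)$ on free ports and satisfies, off $Z$,*
$$|\bar\partial\mathcal Tu-\bar\partial u|\le C\theta\,(\|u\|_\infty+\|\bar\partial u\|_\infty).$$
*The left side vanishes within distance 100 of the ports and caps.*

*Proof.* Let $\chi=1$ within distance 100 of the ports and caps, $\chi=0$ beyond distance 101, and $|d\chi|\le C$. Outside the guards put $\mathcal Tu=u$. On the guard of a free port put $\mathcal Tu=(1-\chi g)u$.

For a pair with $\xi\zeta=\delta$, write $u(\zeta)$ and $u(\xi)$ for the values of $u$ on the two guards, and put
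$$\mathcal Tu=\begin{cases}u(\zeta)+\chi\,g(\zeta)\,\big(u(\xi)-u(\zeta)\big)&\text{on the side of the port},\\ u(\xi)+\chi\,(1-g(\zeta))\,\big(u(\zeta)-u(\xi)\big)&\text{on the side of the cap}.\end{cases}$$
Within distance 100 both lines equal the holomorphic function $g\,u(\xi)+(1-g)\,u(\zeta)$.

In the layer from distance 100 to 101 around a port, $|g|\le\theta$ off $Z$ and $u(\xi)$ is holomorphic. In the layer around a cap, $|1-g|\le\theta$ and $u(\zeta)$ is holomorphic. The estimate follows. ∎

**Lemma 3.6.** *Suppose a model has $\|f\|_\infty\le\varepsilon$, and put $h=\varepsilon\theta^{-1/4}$. There is a model on a finite unbranched covering of $S$, with a constant multiple of the lifted metric, whose error is $f'+f''$, where*
$$\|f'\|_\infty\le Ch,\qquad\|f''\|_\infty\le C\theta h,$$
*and $\operatorname{supp}f'$ is covered by $C\theta^{1/4}\Lambda^2m$ unit balls. Here $m$ is the new weight.*

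*Proof.* By Hodge theory $f=\bar\partial v+\bar\psi$, where $\psi$ is a holomorphic $\mathbb C^n$-valued form. The form $\alpha=dv+\bar\psi$ is closed, $\alpha^{0,1}=f$, and
$$\|\alpha\|_{L^2}^2\le2\|f\|^2_{L^2}\le C\varepsilon^2\Lambda m .$$

On a unit ball $B_j$ of our cover, a primitive of $\alpha$ differs from a Cauchy transform of $f$ by a holomorphic function. So its oscillation $o_j$ is at most $C(\varepsilon+\|\alpha\|_{L^2(3B_j)})$. Therefore
$$\sum o_j\le C\varepsilon\Lambda m.\tag{8}$$

Add to $\alpha$ a very small smooth closed form so that all periods lie in $(h/p)\mathbb Z^{2n}$, for an integer $p\ge h/\varepsilon$. Since the guards are disjoint disks, this form can be chosen to vanish on them.

Through the periods, loops in $S$ act on $(h/p)\mathbb Z^{2n}/h\mathbb Z^{2n}$ by translations. Pass to the corresponding covering of degree $p^{2n}$, and multiply the weight by this degree. Pair the lifts of each cap with the lifts of its port in any way, and lift $F$.

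On the covering, $\alpha$ has a primitive $Y$ with values in the torus $\mathbb C^n/h\mathbb Z^{2n}$. On each fibre $Y$ runs through a coset of $(h/p)\mathbb Z^{2n}$. Call a lift of $B_j$ *bad* if $Y$ does not map it into the open cube $(-h/2,h/2)^{2n}$. The fraction of bad lifts is at most $C(o_j/h+1/p)$. By (8) there are at most $C\theta^{1/4}\Lambda m$ bad balls, with the new weight $m$.

If the 150-neighbourhood of a port or cap meets one of these balls, declare all balls meeting that neighbourhood bad as well. This multiplies their number by at most $C\Lambda$.

Let $\chi$ be the sum of the partition of unity over the good balls. Put $u=-\chi Y$, reading $Y$ in the open cube. Then $|u|+|\bar\partial u|\le Ch$ and, up to the very small added form,
$$f+\bar\partial u=(1-\chi)f-Y\bar\partial\chi .$$
The right side is supported in the bad balls. Its part off $Z$ will be $f'$.

On each 150-neighbourhood $\chi$ is identically 0 or identically 1, so $u$ is holomorphic there. Replace $F$ by $F+\mathcal Tu$. Lemma 3.5 bounds the rest of the error by $C\theta h$. The change of $F$ is at most $C\theta^{-B}h\le\eta$, and the centres and directions of free ports are unchanged. ∎

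## §4. Construction of the curves

**Lemma 4.1.** *Let $S_*$ be a compact Riemann surface with a metric. Let $\Delta$ be a union of open disks, one in each component. There is a constant $C_*$ with the following property. On any finite unbranched covering of $S_*$, with the lifted metric, every bounded $(0,1)$-form $f$ admits a continuous $u$ with $\bar\partial u=f$ off the preimage of $\Delta$ and*
$$\|u\|_\infty+\|\bar\partial u\|_\infty\le C_*\|f\|_\infty .$$

*Proof.* Remove smaller disks inside $\Delta$. Near the closure of what is left there are a nowhere vanishing holomorphic 1-form and a strictly subharmonic function $\psi$. Lift them to the covering.

Split $f$ into pieces $f_j$ supported in small balls of bounded overlap. Let $d_j$ be a smoothing of the distance to the $j$-th ball, with uniformly bounded Laplacian. Given $N$, the function $M\psi-2Nd_j$ is uniformly strictly subharmonic for large $M$.

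Hörmander's estimate [11] with this weight, followed by interior estimates, gives solutions of $\bar\partial u_j=f_j$. Away from the removed disks they satisfy $|u_j|\le C_N\exp(-Nd_j)\|f\|_\infty$.

Balls in all coverings grow at most at a fixed exponential rate. So for large $N$ the sum $\sum u_j$ is bounded independently of the covering. Cut it off inside $\Delta$. ∎

*Proof of Theorem 0.1.* Put $\varepsilon_{j+1}=\varepsilon_j'$. Then $\log(1/\varepsilon_j)$ grows geometrically. Choose $\varepsilon_0$ so small that the total increase of the drift, $C\sum\eta_j$, is less than $d_0/4$. Start with the model of Lemma 2.2.

*First part: making the error small compared with the size.* Suppose we have a model of mesh $\eta$ satisfying (1), in which $F$ is a translate of a disk from Lemma 1.4 near each free port. Apply Lemma 3.1 with $f'=f$, then Lemma 3.3, then Lemma 3.4. We get a model of the same kind, of mesh $\eta'$, with
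$$\|f\|_\infty\lesssim\theta^{3/4}\varepsilon,\qquad\|f\|_*\lesssim\theta^{3/4}\varepsilon\sqrt m,\qquad\mathcal E\lesssim m/\eta .$$
So (1) holds for $\varepsilon'$, and we can repeat.

The sizes satisfy $\Lambda_{j+1}\le K_j^C\Lambda_j\log\Lambda_j$, and $\log K_j$ grows linearly. Hence $\log\Lambda_j=O(j^2)$, whatever $\Lambda_0$ was. But $\log(1/\eta_j)$ grows geometrically. After finitely many steps we therefore have
$$\|f\|_\infty\le\varepsilon,\qquad\Lambda\le1/\eta.\tag{9}$$
Denote the surface $S$ and the metric of this model by $S_*$ and $\sigma_*$. Let $C_*$ be the constant of Lemma 4.1 for the disks given by (B).

*Second part: decreasing the error on coverings of $S_*$.* Suppose (9) holds. Apply Lemma 3.6 and then Lemma 3.1. The number of poles is $\lesssim\theta^{1/4}\Lambda^2m\le\eta^{2n+3}m$. Each has $|\delta|\lesssim\varepsilon\theta^{-1/4}$ and $t\le C|\delta|$. So (3) holds.

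Lemma 3.4 now gives a model of mesh $\eta'$ with error $\lesssim\theta^{3/4}\varepsilon$. The metric has increased by a factor $\lesssim1$. Thus (9) holds for $\varepsilon'$, and we can repeat indefinitely.

No merging occurs in this part. Every surface $S$ is therefore a finite unbranched covering of $S_*$. Its metric satisfies $\sigma_*\le\sigma\le\sigma_*/\eta$, since $\eta/\eta'$ exceeds any factor $\lesssim1$.

*Third part: removing the error.* Take a model from the second part. By Lemma 4.1, there is $u$ on $S$ with $\bar\partial u=-f$ outside some disks that lie in $Z$ and miss the guards, and
$$\|u\|_\infty+\|\bar\partial u\|_\infty\le C_*\eta^{-1}\|f\|_\infty .$$

Apply Lemma 3.5 with $\eta/(2CC_*)$ in place of $\theta$. The error of $F+\mathcal Tu$ is at most $\frac12\|f\|_\infty$. It vanishes within distance 100 of the ports and caps. So this correction can be repeated on the same $S$ and $\Sigma$, with the same metric.

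The corrections converge uniformly, and their sum is at most $C(C_*/\eta)^{B+1}\varepsilon$. Since $C_*$ is fixed, this is less than $d_0/4$ if we have gone far enough in the second part. The limit $F$ is continuous on $\Sigma$ and holomorphic on $\Sigma\setminus Z$. It satisfies (C) and (D) with drift $d_0$.

Let $L'$ be the closed $d_0$-neighbourhood of $L$. By the last part of (C), the set $F^{-1}(L')\setminus Z$ is compact. Let $R$ be a smoothly bounded compact neighbourhood of it in $\Sigma\setminus Z$, with the components on which $F$ is constant omitted.

Property 1 holds by construction, and property 2 follows from (C). Every point of $A\cap L$ lies in $Q$, so by (D) it is within $2n\eta$ of the centre of a free port. This gives property 3. ∎

## §5. Clusters and hulls

**Theorem 5.1.** *Let $O\subset\mathbb C^n$ be open and $x\notin O$. The following are equivalent.*

1. *There is a compact curve $F:R\to\mathbb C^n$ with $x\in F(R)$ and $F(\partial R)\subset O$.*
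2. *There is a compactly supported positive current $T$ of bidimension $(1,1)$ with $x\in\operatorname{supp}T$ and $\operatorname{supp}dT\subset O$.*

*Proof.* Given $F$, take $T=F_*[R]$.

Conversely, choose an open $O'$ with $\operatorname{supp}dT\subset O'\Subset O$. Apply Theorem 0.1 in $D=\mathbb C^n\setminus\operatorname{supp}dT$, where $L$ is the closed 1-neighbourhood of $\operatorname{supp}T$ with $O'$ removed. For $\tau<1$ the boundary of the curve lies in $O'$. If $\tau$ is small, a translation by at most $\tau$ makes the curve pass through $x$ and keeps the boundary in $O$. ∎

To get curves that are closed in all of $D$ we use a theorem of Drinovec Drnovšek and Forstnerič [6, Theorem 1.1 and its proof in §6].

*Let $\psi$ be a smooth strictly plurisubharmonic exhaustion of a domain $D\subset\mathbb C^n$, $n\ge2$. Let $F:R\to D$ be a connected compact curve, and suppose $\psi\circ F>c$ outside the interior of a compact set $R_0\subset\operatorname{int}R$. Then $F$ can be approximated on $R_0$ by proper holomorphic maps $\operatorname{int}R\to D$ that send the complement of $R_0$ into $\{\psi>c\}$.*

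**Definition.** A closed set $A\subset D$ satisfies the *Stokes principle* if the following holds. Let $E\subset D\setminus A$ be compact, and let $h\ge0$ be a continuous function with compact support in $D$. Suppose there are smooth real 1-forms $\gamma_j$, supported in a fixed compact subset of $D$, such that
$$(d\gamma_j)^{1,1}\ge(h-1/j)\,\omega\quad\text{on }D\setminus E.\tag{10}$$
Then $h=0$ on $A$.

**Theorem 5.2.** *Let $D\subset\mathbb C^n$, $n\ge2$, be a pseudoconvex domain, and let $A\subset D$ be closed and nonempty. The following are equivalent.*

1. *$A$ is the cluster of a sequence of irreducible closed analytic curves in $D$.*
2. *For every compact $E\subset D\setminus A$ and every open set meeting $A$, there is a positive closed current of bidimension $(1,1)$ on $D$ whose support misses $E$ and meets the open set.*
3. *$A$ satisfies the Stokes principle.*

*In particular, the support of every nonzero positive closed current of bidimension $(1,1)$ on $D$ is a cluster of analytic curves.*

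*Proof.* $1\Rightarrow2$. Only finitely many of the curves meet $E$, and infinitely many meet the open set.

$2\Rightarrow3$. If $\{h>0\}$ meets $A$, take a current $T$ whose support meets this set and misses $E$. Integrating (10) against $T$ over a fixed compact set gives $0\ge\int T\wedge h\omega-O(1/j)$. This is impossible for large $j$.

$3\Rightarrow1$. Fix a compact $E\subset D\setminus A$ and a small ball centred on $A$. Let $h\ge0$ have compact support in the ball and be positive at the centre. Take a compact $E'\subset D\setminus A$ containing $E$ in its interior. Choose an exhaustion $\psi$ as above and $c$ with $E'\cup\operatorname{supp}h\subset\{\psi<c\}$.

Work in the space of continuous real (1,1)-forms on the compact set $\{\psi\le c+1\}\setminus\operatorname{int}E'$. Consider the convex cone of forms $(d\gamma)^{1,1}-\alpha$, where $\alpha\ge0$ and $\gamma$ has compact support in $\{\psi<c+1\}$. By the Stokes principle, $h\omega$ is not in its closure.

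The Hahn–Banach theorem gives a positive current $T$ that is closed in $\{\psi<c+1\}$, vanishes on $\operatorname{int}E'$, and has $\int T\wedge h\omega>0$. Apply Theorem 0.1 with $L=\{\psi\le c\}$. We get a connected compact curve that meets the ball, misses $E$, and has its boundary in $\{\psi>c\}$.

The theorem quoted above turns it into an irreducible closed curve in $D$ that meets the ball and misses $E$. By a small preliminary translation, we can make this curve different from finitely many given ones.

Now let $E$ run through an exhaustion of $D\setminus A$. Let the radii of the balls tend to zero, and let their centres visit each point of a countable dense subset of $A$ infinitely often. The cluster of the resulting curves is $A$. ∎

Duval and Sibony [7] characterized the points through which there passes a hypersurface avoiding a compact set by means of closed positive (1,1)-forms. The same description holds for curves.

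**Corollary 5.3.** *Let $X\subset\mathbb C^n$ be compact and $x\notin X$. A closed analytic curve in $\mathbb C^n$ passes through $x$ and misses $X$ if and only if there is a smooth closed positive $(n-1,n-1)$-form on $\mathbb C^n$ that vanishes near $X$ but not at $x$.*

*Proof.* Given a curve, smooth its current of integration by convolution. Given a form, apply Theorem 0.1 with $L$ a large ball, extend the curve by [6], and translate it slightly. ∎

## §6. Maximal functions

Bedford and Kalka [2] showed that a smooth maximal plurisubharmonic function is harmonic along the leaves of a foliation, wherever its Levi form has constant rank. For a continuous maximal function there may be no such disk through a given point [12, Example 6.1]. Theorem 0.1 gives curves on which the function is uniformly close to a harmonic one.

**Theorem 6.1.** *Let $u$ be a continuous maximal plurisubharmonic function on $D\subset\mathbb C^n$, and let $x\in\operatorname{supp}(dd^cu)^{n-1}$. For every compact $L\subset D$ and every $\tau>0$ there are a compact curve $F:R\to D$ through $x$, with $F(\partial R)\cap L=\emptyset$, and a holomorphic function $H$ without zeros on $R$, such that*
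$$\big|\,u\circ F+\log|H|\,\big|<\tau\quad\text{on }F^{-1}(L).$$

*Proof.* On $D\times\mathbb C^*$ put $v=u(z)+\log|w|$ and $T=(dd^c\max(v,0))^n$, in the sense of Bedford and Taylor [3]. This is a positive closed current of bidimension (1,1). Since $(dd^cu)^n=0$, it is supported in $\{v=0\}$.

Its projection to $D$ is $(dd^cu)^{n-1}$. To see this, first replace $u$ by a smooth plurisubharmonic function and $\max(\cdot,0)$ by a convex smoothing $\chi$. Against a test form pulled back from $D$, only the term
$$n(\chi')^{n-1}\chi''\,dv\wedge d^cv\wedge(dd^cu)^{n-1}$$
of $(dd^c\chi(v))^n$ contributes. Its integral in $w$ is $(dd^cu)^{n-1}$. The general case follows by uniform approximation.

So $\operatorname{supp}T$ contains a point over $x$. Apply Theorem 0.1 to $T$. As the compact set take the product of a compact neighbourhood of $L\cup\{x\}$ with a sufficiently wide closed annulus. We obtain a curve $(F,H)$ as close to $\{v=0\}$ as we please. Over that neighbourhood $H$ stays in the annulus, so $F(\partial R)$ lies outside the neighbourhood. A small translation makes $F$ pass through $x$. ∎
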